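\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}

\begin{document}
\title[Non-algebraic Hodge classes of arbitrary order]{Symmetric degeneracy loci and non-algebraic Hodge classes of arbitrary order on Fano hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Euler class of an orthogonal bundle of rank $2m$ enters formulas for degeneracy loci with a coefficient $2^{m-1}$. We realize this coefficient on smooth Fano hypersurfaces of dimension $2m$: they carry an integral Hodge class whose smallest algebraic multiple is exactly $2^{m-1}$. We then show that every finite abelian group embeds in the group of middle-dimensional integral Hodge classes modulo algebraic classes of a smooth Fano hypersurface. For $2$-groups the degree can be any integer $d\geq 3$. In particular, no fixed multiple repairs the integral Hodge conjecture for cubics.
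\end{abstract}

\maketitle

Let $A$ be a symmetric matrix of size $2m+1$ whose entries are linear forms on $\PP^{2m+1}$, and let $\lambda$ be a column of $2m+1$ forms of degree $m$. Consider the hypersurface
\begin{equation}\label{eq:X}
X=\{\lambda^tA\lambda=\det A\}\subset\PP^{2m+1}.
\end{equation}
Away from $\det A=0$, the quadratic form $A\perp\langle-\det A\rangle$ is nondegenerate, and $X$ is the locus where the line spanned by $(\lambda,1)$ is isotropic. This is the simplest of the symmetric degeneracy loci studied by Wyser \cite{Wys}. For a smooth projective variety $X$, write $Z^{2r}(X)$ for the group of Hodge classes in $H^{2r}(X,\Z)$ modulo classes of algebraic cycles. The integral Hodge conjecture is the assertion that this group vanishes.

\begin{theorem}\label{thm:euler}
Let $m\geq2$, and let $A$ and $\lambda$ be very general. Then \eqref{eq:X} is a smooth Fano hypersurface, and it carries a Hodge class $\alpha\in H^{2m}(X,\Z)$ such that $j\alpha$ is algebraic if and only if $2^{m-1}$ divides $j$.
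\end{theorem}

The first case is a quintic fourfold. The same method gives arbitrary orders, and unbounded orders in a fixed degree.

\begin{theorem}\label{thm:groups}
Let $\Gamma$ be a finite abelian group of exponent $N$, and let $d\geq3$. Assume that $N$ is a power of $2$, or that $d\geq2N^2$. Then for every sufficiently large even $n$ there is a smooth hypersurface $X\subset\PP^{n+1}$ of degree $d$ such that $Z^n(X)$ contains a subgroup isomorphic to $\Gamma$.
\end{theorem}

These results grew out of a feature of \cite{Wys}. The classes of the two closed $SO(2m,\C)$-orbits on the flag variety contain the factor $2^{m-1}(x_1\cdots x_m\pm y_1\cdots y_m)$, where $y_1\cdots y_m$ is an Euler class $e$. Edidin and Graham \cite{EG} showed that $2^{m-1}e$ is algebraic for every oriented orthogonal bundle, and Field \cite{Field} showed that no smaller positive multiple is algebraic on the classifying space. A projective variety can have many cycles that do not come from the classifying space. One is led to ask:
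\begin{enumerate}
\item Does the obstruction $2^{m-1}$ survive on varieties as simple as Fano hypersurfaces?
\item For hypersurfaces of a given degree, does some fixed integer multiply all integral Hodge classes into algebraic ones?
\item Is the phenomenon confined to the prime $2$?
\end{enumerate}
The theorems answer yes to (1), and no to (2) and (3).

We recall some earlier work. Atiyah and Hirzebruch \cite{AH} disproved the integral Hodge conjecture using torsion classes from classifying spaces. Koll\'ar \cite{Kol} found non-torsion counterexamples by degeneration, a method developed further by Totaro \cite{Tot}. His classes are curve classes on hypersurfaces of general type, outside the middle cohomology. Engel, de Gaay Fortman and Schreieder \cite{EGS} recently found counterexamples on abelian varieties. In the other direction, Voisin proved the conjecture for uniruled threefolds \cite{V06} and cubic fourfolds \cite{V07}, so a Fano counterexample has dimension at least four. Rationally connected counterexamples were found by Colliot-Th\'el\`ene and Voisin \cite{CTV}, and in dimension four by Schreieder \cite{Sch}. They are smooth models of quadric bundles, detected by unramified cohomology. The work closest in spirit to ours is that of Ottem and Rennemo \cite{OR}, who used double covers of symmetric determinantal loci to construct Fano manifolds with torsion in $H^3$. Our hypersurfaces have torsion-free cohomology, and we determine the exact order of each class modulo algebraic classes.

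The proof has two steps. First we construct a polynomial $f$ with a small critical locus, and an integral class on its Milnor fiber with a known algebraic multiple. Pulling back gives smooth hypersurfaces with Hodge classes. Second, we specialize to a singular hypersurface, an open part of which covers an open part of a finite quotient of a quadric or of a Fermat-type hypersurface. An algebraic cycle then produces a cycle invariant under a finite abelian group. A projective representation of that group restricts the class of any such cycle.

Section 1 contains the topological tools and the results on invariant cycles. Section 2 constructs three families of polynomials. Section 3 passes to projective hypersurfaces and proves both theorems.

\section{Preliminaries}

\subsection{Notation}
Varieties are complex. Cycles have integer coefficients, as does cohomology unless we say otherwise. We write $\adj B$ for the adjugate of a matrix $B$.

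A \emph{graded polynomial} of degree $d$ is a weighted homogeneous polynomial $f$ of degree $d$ on an affine space $\V$ whose coordinates have positive integer weights. A \emph{graded map} $\iota:\C^c\to\V$ assigns to each coordinate of weight $e$ a form of degree $e$. An affine-linear map $\C^{c-1}\to\V$ has a \emph{homogenization}, the unique graded map $\C^c\to\V$ that restricts to it on $\{1\}\times\C^{c-1}$. A cycle on $\C^c$ is \emph{conic} if it is invariant under scaling.

\subsection{The cohomology of a function}
For a regular function $f$ on a smooth variety $M$, put
\[ H^j(M,f):=H^j(M,\{\re f>0\}). \]
This is cohomology with supports in $\{\re f\leq0\}$. It has pullbacks, and products $H^i(M,f)\otimes H^j(M,f')\to H^{i+j}(M,f+f')$. If $S\subset M$ is smooth and closed of codimension $e$, the Thom isomorphism gives a Gysin sequence
\begin{equation}\label{eq:gysin}
\cdots\to H^{j-2e}(S,f)\to H^j(M,f)\to H^j(M\setminus S,f)\to H^{j+1-2e}(S,f)\to\cdots.
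\end{equation}
When $S$ is a stratum of a stratification, we call $H^{j-2e}(S,f)$ its \emph{contribution} in degree $j$.

A cycle of codimension $e$ in $M$ supported on $f^{-1}(0)$ has a class in $H^{2e}(M,f)$. We say that the cycle \emph{represents} $\xi$ if its class equals $\xi$ with rational coefficients, and we then call $\xi$ \emph{algebraic}. The cycle itself is always integral. Algebraic classes are preserved by pullbacks, products, Gysin maps and transfers along finite \'etale maps \cite[Chapters 8 and 19]{Ful}.

If $g$ is a form on $\C^a$ with an isolated singularity, then $H^j(\C^a,g)=\widetilde H^{j-1}(g^{-1}(1))$. This group is free, and vanishes for $j\neq a$ \cite{Mil}. Suppose that $E\to M$ is a bundle with a function $g$, and that the pair is locally trivial in the classical topology with fiber $(\C^a,g)$. Then
\begin{equation}\label{eq:leray}
H^{a+i}(E,g)=H^i(M,\mathcal H),
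\end{equation}
where $\mathcal H$ is the local system with fiber $H^a(\C^a,g)$. The same holds if the fiber has further coordinates on which $g$ does not depend.

The next lemma is the topological form of Kn\"orrer periodicity \cite{Kn}.

\begin{lemma}\label{lem:linear}
Let $f=f_0+t_1\varphi_1+\cdots+t_s\varphi_s$ on $M\times\C^s$, where $f_0$ and the $\varphi_i$ are functions on $M$. If the $\varphi_i$ have no common zero, then $H^*(M\times\C^s,f)=0$. If their common zero locus $S$ is smooth, then the Gysin map from $S\times\C^s$ is an isomorphism.
\end{lemma}
\begin{proof}
In the first case, $\{\re f>0\}$ is a bundle of open half-spaces over $M$. The second statement follows from the first and \eqref{eq:gysin}.
\end{proof}

\begin{lemma}\label{lem:cone}
Let $X=\{F=0\}\subset\PP^{n+1}$ be smooth of even dimension $n\geq2$, with hyperplane class $h$, and put $c=n+2$. There is a homomorphism
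\[ \kappa:H^n(X)\to H^c(\C^c,F) \]
with kernel $\Z h^{n/2}$ and torsion-free cokernel. It takes the class of a cycle to the class of its cone. Every algebraic class in $H^c(\C^c,F)$ is the image of the class of a cycle on $X$.
\end{lemma}
\begin{proof}
Let $C=F^{-1}(0)$ and $C^*=C\setminus\{0\}$. We have $H^{n-1}(X)=0$ and $H^{n-2}(X)=\Z h^{n/2-1}$, so $H^n(C^*)=H^n(X)/\Z h^{n/2}$. The Thom isomorphism identifies this group with
\[ H^c(\C^c\setminus\{0\},\C^c\setminus C)=H^c(\C^c,\C^c\setminus C)=H^{c-1}(\C^c\setminus C). \]
Define $\kappa$ by restricting to $\{\re F>0\}$. Since $H^{c-2}(F^{-1}(1))=0$, the Wang sequence of $F:\C^c\setminus C\to\C^*$ shows that this restriction is an isomorphism onto the monodromy invariants. These form a saturated subgroup of the free group $H^{c-1}(F^{-1}(1))$. Compatibility with cones is clear. The last assertion holds because the Chow groups of $X$ surject onto those of the $\C^*$-bundle $C^*$.
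\end{proof}

\subsection{Thom classes of orthogonal bundles}
For a nondegenerate quadratic form $Q$ on $\C^a$, the group $H^a(\C^a,Q)$ is infinite cyclic, and $O(a,\C)$ acts on it by the determinant. We write $\tau$ for a generator. If $a$ is even, Lemma \ref{lem:linear} shows that a maximal isotropic subspace has class $\pm\tau$.

Let $(E,Q)$ be an oriented orthogonal bundle of rank $2r$ on a smooth connected variety $M$. By \eqref{eq:leray}, $H^{2r}(E,Q)$ is infinite cyclic, generated by a Thom class $\tau_E$. A section $\sigma$ therefore gives a class
\[ \tau(\sigma):=\sigma^*\tau_E\in H^{2r}(M,Q(\sigma)). \]
For $\sigma=0$ this is the Euler class of $E$. The following is a version with supports of the result of \cite{EG}; compare the localized Euler class of Oh and Thomas \cite{OT}.

\begin{lemma}\label{lem:EG}
The class $2^{r-1}\tau(\sigma)$ is algebraic.
\end{lemma}
\begin{proof}
Over $\C(M)$ we can split off $r-1$ hyperbolic planes by making at most $r-1$ quadratic extensions. The remaining binary form has square determinant, so it too is hyperbolic. Thus $E$ acquires a maximal isotropic subbundle on a connected finite \'etale cover, of degree $2^i$ with $i\leq r-1$, of a dense open set $M'\subset M$. Its pushforward has class $\pm2^i\tau_E$ over $M'$. Restriction from $M$ to $M'$ is an isomorphism on $H^{2r}(E,Q)$, so the closure of this cycle has class $\pm2^i\tau_E$. Now pull back by $\sigma$.
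\end{proof}

\subsection{Invariant cycles}\label{ssec:inv}
Fix $N\geq2$, and let $g=x_1^N+\cdots+x_a^N$ on $V=\C^a$. For $s\geq0$ and $\eta\in H^a(V,g)$, put
\[ g_s=g+y_1z_1+\cdots+y_sz_s,\qquad \eta_s=\eta\cdot[y_1=0]\cdots[y_s=0]\in H^{a+2s}(V\times\C^{2s},g_s). \]
Let $\Omega\subset V$ be the complement of some of the coordinate hyperplanes.

\begin{lemma}\label{lem:inj}
With rational coefficients, the restriction $H^*(V\times\C^{2s},g_s)\to H^*(\Omega\times\C^{2s},g_s)$ is injective.
\end{lemma}
\begin{proof}
Let $e_i$ be the averaging operator for the group $\mu_N$ acting on $x_i$. On $V\times\C^{2s}$, its image is the cohomology of the quotient. There $x_i^N$ is a coordinate, so this cohomology vanishes by Lemma \ref{lem:linear}. Hence $\prod_i(1-e_i)$ is the identity on the source.

Stratify the complement of $\Omega\times\C^{2s}$ by the set of $x_i$ that vanish. On the contribution of each stratum, some $e_i$ acts as the identity. So the idempotent $\prod_i(1-e_i)$ kills the kernel of the restriction.
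\end{proof}

\begin{prop}\label{prop:quadric}
Let $N=2$ and let $a\geq4$ be even. Choose disjoint sets of coordinates of $V$, of sizes $2m_1+1,\ldots,2m_l+1$. Let $G$ be the group changing an even number of signs in each set, and put $k=m_1+\cdots+m_l$. If a $G$-invariant cycle represents $j\tau_s$ on $\Omega\times\C^{2s}$, then $2^k$ divides $j$.
\end{prop}
\begin{proof}
Put $c=a+2s$ and $Q=g_s$. By Lemma \ref{lem:inj}, the closure of the cycle has class $j\tau_s$ on $\C^c$. An invariant cycle is an integer combination of reduced $G$-stable subschemes. It therefore suffices to treat one such subscheme $Z$, of pure dimension $c/2$, in the cone $C=Q^{-1}(0)$.

Let $L\subset C$ be a maximal isotropic subspace. Then $C\setminus L$ is an affine bundle over $(\C^c/L)\setminus\{0\}$. Hence $CH_i(C)=0$ for $i<c/2$, and $CH_{c/2}(C)$ is generated by $L$. If $Z$ has class $j\tau_s$, it is thus rationally equivalent to $\pm jL$. Chow groups surject onto the graded pieces of the dimension filtration on the Grothendieck group of coherent sheaves \cite[Example 15.1.5]{Ful}. It follows that $[\cO_Z]=\pm j[\cO_L]$ in the Grothendieck group of $C$.

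We now use the theta invariant of Hochster \cite{Hoc}. Let $\Delta=\Delta^+\oplus\Delta^-$ be the spinor module of $Q$. For a finitely generated $\cO_C$-module $\mathcal M$, Clifford multiplication by the tautological vector is an odd operator on $\mathcal M\otimes\Delta$, with square $Q=0$. Multiplication by each partial derivative of $Q$ is null-homotopic, so the homology $H^+\oplus H^-$ is finite-dimensional. The integer
\[ \theta(\mathcal M)=\dim H^+-\dim H^- \]
is additive in exact sequences. For $\mathcal M=\cO_L$ the complex is the Koszul complex of the origin in $L$, so $\theta(\cO_L)=\pm1$. Therefore $\theta(\cO_Z)=\pm j$.

The preimage $\widetilde G$ of $G$ in the spin group acts on the complex $\cO_Z\otimes\Delta$. The nontrivial element of $\ker(\widetilde G\to G)$ acts by $-1$. Hence $H^+$ and $H^-$ are modules over the tensor product of the even Clifford algebras of forms of ranks $2m_1+1,\ldots,2m_l+1$. This is a matrix algebra of size $2^k$, so $2^k$ divides both dimensions.
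\end{proof}

Now let $N$ be arbitrary, let $a=4$, and put
\[ G_1=\{(\zeta_1,\zeta_2,\zeta_3,\zeta_4)\in\mu_N^4\mid\zeta_1\zeta_2=\zeta_3\zeta_4\},\qquad G_0=\{\zeta_3=1\}\subset G_1. \]

\begin{prop}\label{prop:fermat}
There is a $G_1$-invariant class $\eta\in H^4(V,g)$ with the following properties.
\begin{enumerate}
\item $N\eta$ is the class of a $G_1$-invariant cycle.
\item Let $\Omega=\{x_1x_2x_4\neq0\}$. If a $G_0$-invariant cycle represents $j\eta_s$ on $\Omega\times\C^{2s}$, then $N$ divides $j$.
\end{enumerate}
\end{prop}
\begin{proof}
We use the classical linearization of $g$ by clock and shift matrices. Let $\zeta$ be a primitive $N$th root of unity, and let $U,W$ be $N\times N$ matrices with $U^N=W^N=1$ and $UW=\zeta WU$. Choose scalars with $(\epsilon UW)^N=1$ and $\epsilon'^N=-1$, and set
\[ T=x_1U+x_4\epsilon UW+x_2W. \]
Each summand $\zeta$-commutes with the later ones, so the $q$-binomial theorem gives $T^N=x_1^N+x_2^N+x_4^N$. When $x_2=x_4=0$ and $x_1\neq0$, each $N$th root of this scalar is a simple eigenvalue of $T$. By continuity the same holds whenever the scalar is nonzero. Thus $\det(\epsilon'x_3-T)=-g$.

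The Fermat surface $Y=\{g=0\}\subset\PP^3$ is smooth, so the cokernel of $\epsilon'x_3-T$ is a line bundle $\cL$ on $Y$, generated by global sections. Conjugation by $U$ and $W$ induces generators of $G_0$. Hence $U$ and $W$ give lifts of these generators to $\cL$, and their commutator is a primitive $N$th root of unity. Put $\eta=\kappa(c_1(\cL))$. It is $G_1$-invariant because $G_1$ is generated by $G_0$ and scalars. On $\cL^N$ the two lifts commute. The cone over the divisor of a common eigensection proves (1).

For (2), note that $G_0$ acts freely on $\Omega$, with quotient $\overline\Omega\cong(\C^*)^3\times\C$. The given cycle descends to $\{g_s=0\}\subset\overline\Omega\times\C^{2s}$. The part of this hypersurface where $y\neq0$ is an affine bundle over an open subset of an affine space, so its Chow groups vanish in positive codimension. The part where $y=0$ is $\{g=0\}\times\C^s$. So the cycle is rationally equivalent to the product of $\C^s$ with a divisor on $\{g=0\}\subset\overline\Omega$.

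Pull this divisor back to $\Omega$, and let $D$ be its closure in the cone over $Y$. Then $D$ is $G_0$-invariant, and it has class $j\eta$ by Lemmas \ref{lem:linear} and \ref{lem:inj}. On the punctured cone, $\cO(D)$ is pulled back from $Y$. Since $\operatorname{Pic}Y$ embeds in $H^2(Y)$, Lemma \ref{lem:cone} shows that $\cO(D)$ is isomorphic to the pullback of $\cL^j$. Units on the punctured cone are constant, so the commutator of lifts of the two generators does not depend on the lifts. It is trivial for $\cO(D)$, and it is $\zeta^{\pm j}$ for $\cL^j$. Hence $N$ divides $j$.
\end{proof}

\subsection{Slices}
The following definition records what is needed to apply these propositions to a graded polynomial. We keep the notation of Subsection \ref{ssec:inv}, and let $G$ be a subgroup of $\mu_N^a$.

\begin{definition}\label{def:slice}
Let $f$ be a graded polynomial of degree $d$ on $\V$, and let $\xi\in H^c(\V,f)$, where $c=a+2s$.

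A \emph{normal form with multiplier} $\varepsilon\in\Z$ consists of a homogeneous open set $\V^+\subset\V$, a cover $\widetilde\V\to\V^+$ obtained by adjoining $N$th roots of homogeneous units, a map $x:\widetilde\V\to V$ homogeneous of degree $d/N$, and homogeneous functions $y_i,z_i$ on $\V^+$, such that on $\widetilde\V$
\[ f=g(x)+\sum_{i=1}^s y_iz_i,\qquad \xi=\varepsilon\,x^*\eta\cdot[y_1=0]\cdots[y_s=0]. \]

A \emph{slice of degree} $\delta$ for this normal form consists of an affine-linear map $\C^{c-1}\to\V$, an open set $T\subset\C^{c-1}$ mapping into $\V^+$, and an \'etale $G$-cover $\widetilde T\to T$ with a lift to $\widetilde\V$. We require that $x|_{\widetilde T}$ be $G$-equivariant, and that
\[ \Sigma:\C^*\times\widetilde T\to\Omega\times\C^{2s},\qquad(\rho,p)\mapsto(\rho x(p),\,y(p),\,\rho^Nz(p)) \]
be finite \'etale of degree $\delta$.
\end{definition}

\begin{lemma}\label{lem:slice}
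Let $\iota$ be the homogenization of a slice. If a conic cycle represents $\iota^*\xi$, then a $G$-invariant cycle represents $\varepsilon\delta\,\eta_s$ on $\Omega\times\C^{2s}$.
\end{lemma}
\begin{proof}
Pull back along the \'etale map $\C^*\times\widetilde T\to\C^c$, $(\rho,p)\mapsto\rho^N(1,p)$. The conic cycle becomes $\C^*\times Z$, with $Z$ a $G$-invariant cycle on $\widetilde T$. By homogeneity, $\iota^*\xi$ becomes $\varepsilon\,\psi^*\Sigma^*\eta_s$, where $\psi(\rho,p)=(\rho^d,p)$. Now $\C^*\times Z$ is its own pullback under $\psi$, and $\psi^*$ is injective with rational coefficients. So $\C^*\times Z$ represents $\varepsilon\Sigma^*\eta_s$. Push it forward by $\Sigma$.
\end{proof}

\section{Examples}
In each example we bound the critical locus of $f$, construct an integral class with an algebraic multiple, and exhibit a slice.

\subsection{A symmetric matrix and a vector}\label{ssec:ex1}
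Let $m\geq2$. Let $\V$ be the space of pairs $(A,\lambda)$, with $A$ symmetric of size $2m+1$ and $\lambda\in\C^{2m+1}$. Give the entries of $A$ weight $1$ and those of $\lambda$ weight $m$. Put
\[ f=\lambda^tA\lambda-\det A,\qquad c=2m+2. \]

\begin{prop}\label{prop:ex1}
The critical locus of $f$ has codimension at least $c$. There is a class $\xi\in H^c(\V,f)$ such that $2^{m-1}\xi$ is algebraic. It has a normal form with $N=2$, $\eta=\tau$ and multiplier $\pm2$, and a slice of odd degree for the group of even sign changes of $2m+1$ coordinates.
\end{prop}
\begin{proof}
At a critical point, $A\lambda=0$ and $\lambda\lambda^t=\adj A$. These equations force $\det A=0$ and determine $\lambda$ from $A$ up to sign. The codimension is therefore at least $1+(2m+1)=c$.

On $\V^\circ=\{\det A\neq0\}$, the form $A\perp\langle-\det A\rangle$ has square determinant. So it defines an oriented orthogonal bundle of rank $c$. Its value on the section $\sigma=(\lambda,1)$ is $f$, and we obtain $\tau(\sigma)\in H^c(\V^\circ,f)$.

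Stratify $\V\setminus\V^\circ$ by the corank $i\geq1$ of $A$. The $i$th stratum has codimension $i(i+1)/2$, and on it $f$ is a quadratic form in $\lambda$ of rank $2m+1-i$. By \eqref{eq:leray}, it contributes only in degrees at least $2m+1+i^2$. For $i\geq2$ this is at least $c+3$.

The matrices of corank one form a $GL(2m+1,\C)$-orbit $S$, whose stabilizer has Levi factor $O(2m,\C)\times\C^*$. The factor $\C^*$ generates the fundamental group of $GL(2m+1,\C)$. Hence $\pi_1(S)=\Z/2$, and $\mathcal H$ is the sign local system. The contributions of this stratum in degrees $c$ and $c+1$ are
\[ H^0(S,\mathcal H)=0\qquad\text{and}\qquad H^1(S,\mathcal H)=\Z/2. \]
Thus $H^c(\V,f)\to H^c(\V^\circ,f)$ is injective, with cokernel killed by $2$. Let $\xi$ be the unique extension of $2\tau(\sigma)$. By Lemma \ref{lem:EG}, a cycle represents $2^m\tau(\sigma)$ on $\V^\circ$. By injectivity, its closure represents $2^{m-1}\xi$.

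Let $\V^+$ be the set where all leading principal minors of $A$ are nonzero. There, Gram--Schmidt gives $\lambda^tA\lambda=\sum a_ip_i^2$ with $\prod a_i=\det A$. Adjoining the $\sqrt{a_i}$ trivializes the orthogonal bundle. We obtain a normal form with $s=0$, multiplier $\pm2$, and
\[ x=\Big(\sqrt{a_1}\,p_1,\ldots,\sqrt{a_{2m+1}}\,p_{2m+1},\ \sqrt{-1}\prod_i\sqrt{a_i}\Big). \]
For the slice take
\[ A=\diag(a_1,\ldots,a_{2m},1),\qquad\lambda=(1,\ldots,1,w)^t, \]
with $T=\{a_1\cdots a_{2m}\neq0\}$. Let $\widetilde T$ be the cover given by $a_i=r_i^2$. After reordering,
\[ x=(r_1,\ldots,r_{2m},\ \sqrt{-1}\,r_1\cdots r_{2m},\ w). \]
The deck group acts by the even sign changes of the first $2m+1$ coordinates. Let $\Omega$ be the set where these coordinates are nonzero. The exponent matrix of the monomials $\rho r_1,\ldots,\rho r_{2m},\rho r_1\cdots r_{2m}$ has determinant $\pm(2m-1)$. So $\Sigma$ is finite \'etale of degree $2m-1$.
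\end{proof}

\begin{remark}
On a smooth quadric of dimension $2m$, the difference of the two rulings is, up to sign, the Euler class of the orthogonal bundle $\ell^\perp/\ell$. The map $\kappa$ sends it to $\pm2\tau$. So $\xi$ should be thought of as the Euler class of the rank $2m$ bundle $\sigma^\perp/\sigma\cong\lambda^\perp$, extended across the locus where $A$ degenerates. The proofs do not use this interpretation.
\end{remark}

\subsection{Sums of symmetric determinants}\label{ssec:ex2}
Let $(e,\nu)$ be $(1,3)$ or $(2,2)$. Let $B_1,\ldots,B_\nu$ be generic symmetric matrices of size $e+2$. Write $B_i'$ and $B_i''$ for the upper left blocks of $B_i$ of sizes $e+1$ and $e$, and put $\varphi_i=\det B_i'$ and $a_i=\det B_i''$. Define
\[ f_1=\begin{cases}a_1a_2a_3-\det B_1-\det B_2-\det B_3&\text{if }e=1,\\ a_1a_2-\det B_1-\det B_2+w^2&\text{if }e=2,\end{cases}\qquad c_1=2\nu+4. \]
For $e=2$ this is graded of degree $4$, with $w$ of weight $2$. For $e=1$ it can be graded of any degree $d\geq3$ other than $4$. To do so, take $(d_1,d_2,d_3)=(1,1,d-2)$ if $d$ is odd and $(2,2,d-4)$ if $d$ is even. Give the diagonal of $B_i$ these weights, in cyclic order starting from $d_i$. Give each other entry the average of the two corresponding diagonal weights.

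Let $f$ be the sum of $k\geq1$ copies of $f_1$ in disjoint sets of variables, and put $c=kc_1$.

\begin{prop}\label{prop:ex2}
The critical locus of $f$ has codimension at least $c$. There is a class $\xi\in H^c(\V,f)$ such that $2^k\xi$ is algebraic. It has a normal form with $N=2$, $\eta=\tau$ and multiplier $\pm1$, and a slice of degree $1$ for the group of even sign changes in each of $k$ disjoint triples of coordinates.
\end{prop}
\begin{proof}
For the first two assertions and the normal form it suffices to treat $k=1$, and then take products.

\emph{The critical locus.} Put $\mu_i=\prod_{l\neq i}a_l$. At a critical point we have $w=0$ (if $e=2$) and
\begin{equation}\label{eq:crit}
\adj B_i=\mu_i\,(\adj B_i''\oplus0)\qquad\text{for all }i.
\end{equation}
The right side is singular, so $\det B_i=0$. Multiplying by $B_i$ gives $\mu_ia_i=0$. So some $a_i$ vanishes, say $a_1$. For $i\neq1$ we then have $\adj B_i=0$, which is a condition of codimension $3$. Fix these $B_i$, and with them $\mu_1$. It remains to see that $B_1$ is confined to codimension $4$.

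If the right side of \eqref{eq:crit} vanishes for $i=1$, this holds because the locus $\adj B_1=0$ is irreducible and is not contained in $\{a_1=0\}$. Otherwise $B_1''$ has a one-dimensional kernel, and $B_1$ annihilates it. This imposes three conditions. Given them, $\adj B_1$ is a scalar multiple of $\adj B_1''\oplus0$. The scalar is a nonconstant function of the lower right $2\times2$ block, so requiring it to equal $\mu_1$ is a fourth condition.

\emph{The class.} Let $t_i$ be the last diagonal entry of $B_i$, and let $\beta_i$ be the rest of its last column. Then
\[ -\det B_i=\beta_i^t(\adj B_i')\beta_i-t_i\varphi_i. \]
Let $\V^\circ$ be the open set where every $B_i'$ has rank at least $e$. Its closed subvariety $S=\{\varphi_1=\cdots=\varphi_\nu=0\}$ is smooth and connected, of codimension $\nu$. On an \'etale $\{\pm1\}^\nu$-cover of $S$ we can write $\adj B_i'=v_iv_i^t$. The last entry $P_i$ of $v_i$ satisfies $P_i^2=a_i$. Hence $f|_S$ is the sum of the squares of the four functions
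\[ v_1^t\beta_1,\ \ldots,\ v_\nu^t\beta_\nu,\qquad P_1\cdots P_\nu,\qquad\text{and $w$ if $e=2$}. \]
Changing the sign of one $v_i$ changes the signs of exactly two of them. They therefore define a section $\sigma$ of an \emph{oriented} orthogonal bundle of rank $4$ on $S$. Let $\xi^\circ\in H^{c_1}(\V^\circ,f)$ be the Gysin image of $\tau(\sigma)$. By Lemma \ref{lem:EG}, $2\xi^\circ$ is algebraic.

Stratify $\V\setminus\V^\circ$ by the ranks of the $B_i'$. A stratum on which some $\varphi_i\neq0$ contributes nothing, by Lemma \ref{lem:linear}. On any other stratum $\prod a_i=0$, so $f$ is a quadratic form of constant rank in the $\beta_i$ and $w$. By \eqref{eq:leray}, the contribution vanishes in degrees below twice the codimension plus this rank. A block $B_i'$ of rank $e$ adds $2+1$ to this number, a block of smaller rank adds at least $6$, and $w$ adds $1$. At least one block has smaller rank, so the total is at least $c_1+2$.

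Consequently $H^{c_1}(\V,f)\to H^{c_1}(\V^\circ,f)$ is an isomorphism. Let $\xi$ be the extension of $\xi^\circ$. Taking the closure of a cycle shows that $2\xi$ is algebraic.

\emph{The slice.} Let $\V^+=\{\prod a_i\neq0\}$, and let $\left(\begin{smallmatrix}y_i&p_i\\p_i&q_i\end{smallmatrix}\right)$ be the Schur complement of $B_i''$ in $B_i$. Put $z_i=-a_iq_i$. Then
\[ -\det B_i=a_ip_i^2+y_iz_i,\qquad\varphi_i=a_iy_i. \]
Adjoin the $\sqrt{a_i}$, and let $x$ consist of the functions $\sqrt{a_i}\,p_i$, the product $\prod\sqrt{a_i}$, and $w$ if $e=2$. Along $S$, choose $v_i$ with $P_i=\sqrt{a_i}$. Then $v_i^t\beta_i=\sqrt{a_i}\,p_i$, so $x$ restricts to $\sigma$. By the projection formula we have a normal form with multiplier $\pm1$.

In each of the $k$ summands, take every $B_i$ block diagonal, with blocks of sizes $e$ and $2$ and with $y_i,q_i$ free. Further, set
\[ \begin{array}{lll}(B_1'',B_2'',B_3'')=(a_1,a_2,1),&(p_1,p_2,p_3)=(b,1,w)&\text{if }e=1,\\[2pt] B_i''=\diag(1,a_i),&(p_1,p_2)=(b,1)&\text{if }e=2.\end{array} \]
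Here $a_1,a_2,w$ are free. We take $b=1$ in the first summand and $b$ free in each of the others. This gives $c-1$ coordinates in all. Let $T$ be the set where all the $a_1,a_2,b$ are nonzero, and let $\widetilde T$ be given by $a_1=r_1^2$, $a_2=r_2^2$ in each summand. After reordering, each summand has
\[ x=(r_1b,\ r_2,\ r_1r_2,\ w), \]
and the deck group acts by even sign changes of the first three coordinates. Let $\Omega$ be the set where all these triples have nonzero entries. Both monomial maps
\[ (\rho,r_1,r_2)\mapsto(\rho r_1,\rho r_2,\rho r_1r_2),\qquad(b,r_1,r_2)\mapsto(r_1b,r_2,r_1r_2) \]
are automorphisms of $(\C^*)^3$. Hence $\Sigma$ is an isomorphism.
\end{proof}

\subsection{Cyclic covers of arbitrary degree}\label{ssec:ex3}
For $e=1$, the previous example used the double cover of the cone of singular symmetric $2\times2$ matrices. We now replace that cone by $\C^2/\mu_N$. Let $N\geq3$ and $c=10$. On $\V=\C^{15}$, put $\varphi_i=a_ib_i-p_i^N$ and
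\[ f=\sum_{i=1}^3\big(a_i\lambda_i^N+t_i\varphi_i\big)+(b_1b_2)^{N-1}b_3. \]
This can be graded of any degree $d\geq2N^2$. Choose $\alpha,\beta\in\{1,\ldots,N\}$ with $\alpha\equiv d$ and $\beta\equiv-d$ modulo $N$. Put $\beta_1=\beta_2=\beta$ and $\beta_3=d-2(N-1)\beta$. Give $a_i,b_i,p_i,\lambda_i,t_i$ the weights
\[ \alpha,\qquad\beta_i,\qquad(\alpha+\beta_i)/N,\qquad(d-\alpha)/N,\qquad d-\alpha-\beta_i. \]
All of these are positive integers.

\begin{prop}\label{prop:ex3}
The critical locus of $f$ has codimension at least $10$. There is a class $\xi\in H^{10}(\V,f)$ such that $N\xi$ is algebraic. It has a normal form with multiplier $1$ for the class $\eta$ of Proposition \ref{prop:fermat}, and a slice of degree $2N-1$ for the group $G_0$ and the set $\Omega=\{x_1x_2x_4\neq0\}$.
\end{prop}
\begin{proof}
\emph{The critical locus.} At a critical point we have, for each $i$,
\[ \lambda_i^N+t_ib_i=0,\qquad t_ip_i=0,\qquad\varphi_i=0,\qquad t_ia_i+\mu_i=0, \]
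where $\mu_i$ is the derivative of $(b_1b_2)^{N-1}b_3$ with respect to $b_i$. The first three equations have codimension $3$ in the five variables of index $i$, as one sees by separating the cases $t_i=0$ and $t_i\neq0$. Moreover $b_i\mu_i=-t_ip_i^N=0$, so some $b_i$ vanishes. For that index, $b_i=p_i=\lambda_i=0$, and the last equation is a further condition on $(a_i,t_i)$. The codimension is thus at least $3+3+4$.

\emph{The class.} Let $\V^\circ$ be the set where $(a_i,b_i,p_i)\neq0$ for all $i$, and let $S=\{\varphi_1=\varphi_2=\varphi_3=0\}\subset\V^\circ$. Then $S$ is smooth and connected. It has an \'etale $\mu_N^3$-cover given by
\[ a_i=P_i^N,\qquad b_i=R_i^N,\qquad p_i=P_iR_i, \]
on which $\zeta_i$ sends $(P_i,R_i)$ to $(\zeta_iP_i,\zeta_i^{-1}R_i)$. On this cover $f=g(\sigma)$, where
\[ \sigma=\big(P_1\lambda_1,\ P_2\lambda_2,\ P_3\lambda_3,\ (R_1R_2)^{N-1}R_3\big). \]
The deck group acts on $\sigma$ through $G_1$. So $\sigma$ is a section of the associated bundle $E\to S$ with fiber $(V,g)$. By \eqref{eq:leray}, $H^4(E,g)=H^4(V,g)^{G_1}$. Thus $\eta$ defines a class $\eta_E$, and $N\eta_E$ is algebraic by Proposition \ref{prop:fermat}(1). Let $\xi^\circ\in H^{10}(\V^\circ,f)$ be the Gysin image of $\sigma^*\eta_E$.

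Stratify each space of triples $(a_i,b_i,p_i)$ into
\[ \{\varphi_i\neq0\},\qquad\{\varphi_i=0,\ a_i\neq0\},\qquad\{a_i=p_i=0,\ b_i\neq0\},\qquad\{0\}, \]
and give $\V\setminus\V^\circ$ the product stratification. A stratum with a factor of the first kind contributes nothing, by Lemma \ref{lem:linear}. On the others $f=\sum a_i\lambda_i^N$, because one factor is the origin. By \eqref{eq:leray}, factors of the remaining three kinds add $3$, $4$ and $6$ respectively to the lowest degree of the contribution. That degree is therefore at least $12$. Hence $\xi^\circ$ extends uniquely to a class $\xi$ on $\V$, and $N\xi$ is algebraic.

\emph{The slice.} On $\V^+=\{b_1b_2b_3\neq0\}$, adjoin $R_i=b_i^{1/N}$. For $i\leq3$ put
\[ x_i=p_i\lambda_i/R_i,\qquad y_i=\varphi_i,\qquad z_i=t_i+\lambda_i^N/b_i, \]
and put $x_4=(R_1R_2)^{N-1}R_3$. Then $f=g(x)+\sum y_iz_i$, and $x$ restricts to $\sigma$ along $S$. So this is a normal form with multiplier $1$.

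For the slice, set $p_1=p_2=p_3=b_3=\lambda_1=\lambda_2=1$ and leave the other nine coordinates free. Let $T=\{b_1b_2\neq0\}$. Obtain $\widetilde T$ by adjoining $R_1$ and $R_2$, and take $R_3=1$. Then $R_1,R_2,\lambda_3,y,z$ are coordinates on $\widetilde T$, and
\[ x=\big(R_1^{-1},\ R_2^{-1},\ \lambda_3,\ (R_1R_2)^{N-1}\big). \]
The deck group acts through $G_0$. The exponent matrix of $\rho R_1^{-1}$, $\rho R_2^{-1}$, $\rho(R_1R_2)^{N-1}$ has determinant $2N-1$, which is therefore the degree of $\Sigma$.
\end{proof}

\section{Hypersurfaces as Pullbacks of Universal Loci}

\subsection{Generalities}
We now treat the affine hypersurface $f^{-1}(0)$ as a universal locus. A graded map $\iota:\C^c\to\V$ pulls it back to $X_\iota=\{f\circ\iota=0\}\subset\PP^{c-1}$.

\begin{prop}\label{prop:general}
Let $c=n+2\geq4$ be even, and let $f$ be a graded polynomial of degree $d$ whose critical locus has codimension at least $c$. Let $\Lambda\subset H^c(\V,f)$ be the group of classes having a nonzero algebraic multiple. For a very general graded map $\iota$, the hypersurface $X_\iota$ is smooth of degree $d$, and there is a homomorphism
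\[ \Phi:\Lambda\to Z^n(X_\iota) \]
with the following properties.
\begin{enumerate}
\item If $\xi$ is algebraic, then $\Phi(\xi)=0$.
\item If $\Phi(\xi)=0$, then $\iota_0^*\xi$ is represented by a conic cycle for every graded map $\iota_0:\C^c\to\V$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\mathcal B$ be the vector space of graded maps. For each nonzero $p\in\C^c$, evaluation at $p$ is a linear surjection $\mathcal B\to\V$. The pairs $(\iota,[p])$ for which $\iota(p)$ is a critical point of $f$ therefore form a set of dimension at most $\dim\mathcal B+(c-1)-c$. It does not dominate $\mathcal B$. Away from it, the total space of the family of the $X_\iota$ is smooth. By generic smoothness, $X_\iota$ is smooth for $\iota$ in a dense open set $\mathcal B^\circ$.

Let $\iota\in\mathcal B^\circ$ and $\xi\in\Lambda$. A nonzero multiple of $\iota^*\xi$ is algebraic. Since the cokernel in Lemma \ref{lem:cone} is torsion-free, $\iota^*\xi=\kappa(\alpha)$ for some $\alpha\in H^n(X_\iota,\Z)$, unique modulo $h^{n/2}$. A nonzero multiple of $\alpha$ is algebraic, so $\alpha$ is a Hodge class. Put $\Phi(\xi)=[\alpha]$. By Lemma \ref{lem:cone}, $\Phi(\xi)=0$ exactly when $\iota^*\xi$ is algebraic, and then a conic cycle represents $\iota^*\xi$. This proves (1).

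The groups $H^c(\C^c,f\circ\iota)$ form a local system on $\mathcal B^\circ$, and $\iota^*\xi$ is a section of it. Pairs of subschemes of dimension $n/2$ in the $X_\iota$ are parametrized by countably many irreducible varieties, each projective over $\mathcal B^\circ$. On each of them, the class of the cone over the difference of the two cycles is locally constant. Hence the set $\mathcal B_\xi\subset\mathcal B^\circ$ where $\iota^*\xi$ is algebraic is a countable union of closed subvarieties. The group $\Lambda$ is countable. So a very general $\iota$ lies outside every $\mathcal B_\xi$ that differs from $\mathcal B^\circ$.

Fix such an $\iota$, and suppose $\Phi(\xi)=0$. Then $\mathcal B_\xi=\mathcal B^\circ$, so one of the parameter varieties of representing cycles maps onto $\mathcal B^\circ$. Given $\iota_0$, choose a line in $\mathcal B$ through $\iota_0$ meeting $\mathcal B^\circ$, and a curve in that parameter variety dominating the line. Normalize the line in the function field of this curve, and take closures of the cycles. We obtain a smooth curve $D\to\mathcal B$, a point $o\in D$ over $\iota_0$, and a cycle $\mathcal Z$ on $\C^c\times D$. It is supported on $\{f\circ\iota_u=0\}$ and has conic fibers, and $\mathcal Z_u$ represents $\iota_u^*\xi$ for general $u\in D$.

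Let $\omega$ be the difference between the class of $\mathcal Z$ and the pullback of $\xi$ to $\C^c\times D$. A homology class of the pair $(\C^c,\{\re f\circ\iota_0>0\})$ is given by a finite chain whose boundary lies in $\{\re f\circ\iota_0>0\}$. By compactness, the same chain is a relative cycle in all fibers near $o$, and its pairing with $\omega$ is constant there. The pairing is zero on general fibers, so it is zero at $o$. Thus $\omega$ vanishes rationally on the fiber over $o$, and $\mathcal Z_o$ represents $\iota_0^*\xi$.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:euler}]
Take $f$ and $\xi$ from Proposition \ref{prop:ex1}. The $X_\iota$ are exactly the hypersurfaces \eqref{eq:X}. They have degree $2m+1$ in $\PP^{2m+1}$, so the smooth ones are Fano. Apply Proposition \ref{prop:general}, and let $\alpha$ be a Hodge class representing $\Phi(\xi)$. Then $2^{m-1}\alpha$ is algebraic.

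Suppose that $j\alpha$ is algebraic. Apply Proposition \ref{prop:general}(2) to $j\xi$ and the homogenization of the slice. By Lemma \ref{lem:slice}, an invariant cycle represents $2j(2m-1)\tau$ on $\Omega$. By Proposition \ref{prop:quadric}, $2^m$ divides $2j(2m-1)$. Hence $2^{m-1}$ divides $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
We may assume $N\geq2$. If $N=2^k$, take $f$, $\xi$ and $c$ from Proposition \ref{prop:ex2}. Otherwise take them from Proposition \ref{prop:ex3}. In both cases grade $f$ in degree $d$. For $l\geq0$, put
\[ f'=f+\sum_{i=1}^l u_iu_i'u_i'', \]
where $u_i,u_i',u_i''$ are new variables of weights $1,1,d-2$. The critical locus of $f'$ has codimension at least $c+2l$. For $I\subset\{1,\ldots,l\}$, define
\[ \xi_I=\xi\cdot\prod_{i\in I}[u_i=0]\cdot\prod_{i\notin I}[u_i'=0]\in H^{c+2l}(\V\times\C^{3l},f'). \]
Each $N\xi_I$ is algebraic. So Proposition \ref{prop:general} gives a smooth hypersurface $X$ of degree $d$ and dimension $n=c+2l-2$, and a homomorphism
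\[ (\Z/N)^{2^l}\to Z^n(X),\qquad(j_I)\mapsto\Phi\Big(\sum_I j_I\xi_I\Big). \]

We show that it is injective. Let $(j_I)$ be in the kernel, and fix $I$. Restrict to the open set where $u_i'\neq0$ for $i\in I$ and $u_i\neq0$ for $i\notin I$. There $\xi_J$ vanishes for every $J\neq I$. Extend the normal form of $\xi$ by the pairs $(y,z)=(u_i,u_i'u_i'')$ for $i\in I$ and $(y,z)=(u_i',u_iu_i'')$ for $i\notin I$. This is a normal form for $\sum_J j_J\xi_J$ with multiplier $\pm j_I$. Extend the slice by setting the $l$ inverted variables equal to $1$ and leaving the other $2l$ free. Its degree is unchanged, so it is $1$ or $2N-1$, and in either case prime to $N$.

Now apply Proposition \ref{prop:general}(2) and Lemma \ref{lem:slice}, followed by Proposition \ref{prop:quadric} if $N=2^k$ and by Proposition \ref{prop:fermat}(2) otherwise. We find that $N$ divides $j_I$, which proves injectivity.

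Finally, $\Gamma$ embeds in $(\Z/N)^{2^l}$ for every sufficiently large $l$.
\end{proof}

\begin{remark}
Taking $l=0$, the proof gives a class of exact order $2^k$ on a hypersurface of dimension $10k-2$ in every degree $d\geq3$ other than $4$, and on a quartic of dimension $8k-2$. So in each fixed degree, the largest finite order occurring in $Z^n$ grows at least exponentially with $n$. For odd primes $p$, our construction needs a degree that grows with $p$. It does not decide whether every prime occurs in a single fixed degree.
\end{remark}

\end{document}
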